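# Intrinsic Diophantine approximation on spheres and the interior of the Lagrange spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, for every $n\ge1$, where the Lagrange spectrum $\mathscr L(S^n)$ of the $n$-sphere contains intervals. An open set $I\subset\mathbb R$ contains an interval of $\mathscr L(S^n)$ if and only if the points with Lagrange number in $I$ form a set of Hausdorff dimension greater than $1/2$. Otherwise $\mathscr L(S^n)\cap I$ has Lebesgue measure zero. The same holds for every rational quadric of real rank one that has a rational point. The main step shows that smooth images of products of Möbius Cantor sets contain intervals, in any dimension and without perturbation.

## 1. Introduction

### 1.1. Motivation

Say that a nonzero vector $\mathbf p\in\mathbb Z^{n+1}$ is *Pythagorean* if its length $q$ is an integer. The ray through an irrational point $P\in S^n$ misses all such vectors. The lower limit of their distances from the ray is $1/L(P)$, where
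$$L(P)=\limsup_{q\to\infty}\frac1{q\,|P-\mathbf p/q|}.$$
The finite values of $L(P)$ form the Lagrange spectrum $\mathscr L(S^n)$.

For $n=1$, Cha and Kim [CK1] describe the values below $2$, which form a discrete sequence, and they point out how little is known for general $n$. At the other extreme, every sufficiently large value occurs [PP, AMU]. At what point does it first become possible to prescribe $L(P)$ freely in some interval?

**Theorem 1.1.** *Let $n\ge1$ and*
$$t_*=\inf\big\{t:\ \dim\{P\in S^n:L(P)<t\}>\tfrac12\big\}.$$
*Then $\mathscr L(S^n)\cap(0,t_*]$ has Lebesgue measure zero, and $\mathscr L(S^n)\cap(t_*,t_*+\epsilon)$ contains an interval for every $\epsilon>0$.*

Throughout, $\dim$ is Hausdorff dimension and intervals are nondegenerate. The number $t_*$ is finite because badly approximable points have full dimension [KM].

### 1.2. General setting and description of main result

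Let $\langle\,,\rangle$ be a form of signature $(n+1,1)$. Let $\Lambda\subset\mathbb R^{n+2}$ be a lattice on which it is integral, and assume that the set $\mathcal Z$ of nonzero null vectors of $\Lambda$ is nonempty. On one sheet $\mathbb H$ of the hyperboloid $\langle x,x\rangle=-1$, put
$$\operatorname{Ht}(x)=\max_{z\in\mathcal Z}|\langle x,z\rangle|^{-1}.$$
For $P\in\partial\mathbb H$, let $L(P)$ be the upper limit of $\operatorname{Ht}$ along a geodesic ray ending at $P$. Let $\mathscr L$ be the set of finite values of $L$. For the standard lattice $\mathbb Z^{n+1,1}$ this agrees with §1.1 (see §6.1).

**Theorem 1.2 (Main Theorem).** *For every open set $I\subset\mathbb R$, the following are equivalent.*

1. *$\mathscr L\cap I$ contains an interval.*
2. *$\mathscr L\cap I$ has positive Lebesgue measure.*
3. *$\dim\{P:L(P)\in I\}>1/2$.*

Theorem 1.1 follows on taking $I=(0,t)$. The Main Theorem rests on the following result, whose terms are defined in §2.1.

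**Theorem 1.3.** *Let $K_1,K_2\subset\mathbb R^n$ be the limit sets of two full Schottky systems, assumed arithmetic if $n=1$. Suppose that $\dim K_1+\dim K_2>1$. Let $f$ be a real $C^1$ function defined near a point of $K_1\times K_2$ at which both of its partial gradients are nonzero. Then $f(K_1\times K_2)$ contains an interval.*

The case $n=1$ is needed for every sphere, because the relevant Cantor sets may lie on a circle.

The lattice of binary quadratic forms gives the classical Lagrange spectrum, up to a constant factor. There the dimension estimates of [MMPV] give $t_*=3.334384\ldots$, so the classical spectrum has intervals below $\sqrt{12}$. Moreira [Mo] asked whether its interior begins at the first point $t_1$ where the dimension in Theorem 1.1 *reaches* $1/2$. Our result shows that it does, unless that dimension equals exactly $1/2$ on an interval. We do not rule out this coincidence.

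### 1.3. Outline of proof and organization of the paper

Fix $\lambda$ and consider the tree of small cylinders of $K_1\times K_2$ that lie near the hypersurface $f=\lambda$. On average over $\lambda$, this tree grows exponentially. We prove that a tree which has grown at nearly the average rate for long enough continues to do so forever. This is an open condition on $\lambda$.

In §2 we discard a few cylinders so that no slice of codimension one or two is too large. In §3 we set up the tree. In §4 we show that it contains many "rectangles", made of two nearby pasts and two futures, on which the nonlinearity of the Möbius maps produces a small nonzero displacement. In §5 we deduce that the positions of the cylinders relative to the hypersurface are nearly invariant under this displacement. They are therefore evenly spread, and the tree grows for one more step. The Main Theorem is proved in §6.

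### 1.4. Related literature

For the spectra of circles and $2$-spheres, see [CK1, CK2, KS]. For the classical spectrum, the first intervals below Hall's ray were recently found by Yamada [Y], by computer, above $4.511$.

Moreira and Yoccoz [MY] proved that *generic* pairs of regular Cantor sets with dimension sum above one have sums containing intervals; see [AMZ] for the plane. Lima and Moreira [LM] deduced a phase transition for generic dynamical spectra of surface horseshoes. These results require a perturbation, so they do not apply to a given arithmetic spectrum. For given nonlinear Cantor sets on the line, Algom, Rodriguez Hertz and Wang [ARW] recently obtained sums of positive measure.

Several ideas below are borrowed. The renormalized configurations come from [MY]. Section 2 adapts the local averaging method of Hochman and Shmerkin [HS], and Lemma 2.1 is a variant of a density theorem of Guivarc'h and Raugi [GR]. Section 5 is modelled on the exponential drift of Benoist and Quint [BQ]. Lemma 3.4 is a closing lemma in the spirit of [EMV]. Isolating a maximum by passing to a subsystem, as in §6.4, follows [Mo, MR].

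## 2. Schottky systems and their slices

### 2.1. Definitions

Let $U,U^-$ be disjoint closed round balls in $\mathbb R^n\cup\{\infty\}$. A *Schottky system* is a finite set $\mathcal S$ of at least two Möbius maps, each sending the complement of $U^-$ into $U$, such that the balls $a(U)$ are pairwise disjoint and so are the balls $a^{-1}(U^-)$. Its limit set is $K\subset U$. The inverses form a Schottky system with limit set $K^-\subset U^-$.

The smallest sphere containing $K$ is invariant under $\mathcal S$, so it contains $K^-$, and conversely. The system is *full* if this sphere is the whole space. For $n=1$, the system is *arithmetic* if there are a Euclidean space $E$ and a lattice in $\mathfrak{sl}_2(\mathbb R)\oplus E$ such that every $a\in\mathcal S$ has a lift $\tilde a=\operatorname{Ad}(a)\oplus O_a$ preserving the lattice, with $O_a$ orthogonal.

Let $\iota$ be inversion in the unit sphere. We normally use coordinates in which $U=\{|x|\le r_0\}$ with $r_0<1$, and $U^-=\iota U$. Put
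$$h_\beta(x)=\iota(\iota x-\beta)=x+2(\beta\cdot x)x-|x|^2\beta+O(|\beta|^2|x|^3),$$
so that $h_\beta h_{\beta'}=h_{\beta+\beta'}$. A *word* is a composition of elements of $\mathcal S$. For a word $a$, put $a^*=\iota a^{-1}\iota$ and $\beta(a)=a^*(0)\in U$. Then
$$a(x)=a(0)+Da(0)\,h_{\beta(a)}(x).$$
The maps $a^*$ form the *dual* system, and $(ab)^*=b^*a^*$. The *size* of $a$ is $r(a)=|Da(0)|=r(a^*)$.

We use the following standard facts on separated conformal iterated function systems.

- On $U$, the map $a/r(a)$ is uniformly bi-Lipschitz with bounded second derivative. Also $r(ab)\asymp r(a)r(b)$.
- If $\delta=\dim K$, then $K$ carries an Ahlfors $\delta$-regular probability measure $\mu$, and $\mu|_{aK}\asymp r(a)^\delta a_*\mu$.
- For a suitable $c$, there are $\asymp r^{-\delta}$ words with size in $[cr,r]$.
- Only $O(1)$ words of size $\asymp r$ have $a(U)$ meeting a given ball of radius $r$.

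### 2.2. Prescribing derivatives

**Lemma 2.1.** *Let $\mathcal S$ be full, and use coordinates in which one generator $e$ is a linear contraction. Given $g_1,\dots,g_N\in\mathbb R_+SO(n)$ and $\eta>0$, there are $c>0$ and words $s_i$ with $s_i(U)\subset B(0,\eta)$ and $\|c^{-1}Ds_i-g_i\|<\eta$ on $U$.*

*Proof.* Let $\Omega$ be the closed group generated by all the matrices $Da(0)$. By the chain rule it contains $Da(x)$ for $x\in K$. A generator other than $e$ does not fix $\infty$, so for some $\beta\ne0$ we have $Dh_\beta(x)\in\Omega$ for all $x\in K$.

If $x\in K$, then $e^mx\in K$, and $e^mx/r(e)^m\to x$ along a subsequence. Differentiating at $0$, we find that the Lie algebra of $\Omega$ contains
$$(\beta\cdot x)\,\mathrm{Id}+x\beta^{T}-\beta x^{T}.$$
Since $K$ spans $\mathbb R^n$, this holds for every $x$. Hence $\Omega\supset\mathbb R_+SO(n)$.

Approximate each $g_i$ by a product of matrices $Da(0)^{\pm1}$. Choose $m$ so that the $m$-th powers of all these matrices are nearly positive scalars. For each occurrence of an inverse $Da(0)^{-1}$, replace it by $Da(0)^{m-1}$ and append $Da(0)^m$ to every other product. The new products involve no inverses and approximate the $g_i$ up to a common scalar.

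Finally, turn each product $Db_1(0)\cdots Db_s(0)$ into the word $e^{m'}b_1e^{m'}\cdots b_se^{m'}$. Pad these words so that all contain equally many blocks $e^{m'}$, and take $m'$ large with $e^{m'}$ nearly a positive scalar. ∎

### 2.3. Slices of codimension one and two

Until the end of §5 we fix two systems as in Theorem 1.3, with dimensions $d_1,d_2$. Put
$$d=d_1+d_2,\qquad \sigma=d-1>0,\qquad \kappa=\min(d_1,1)+\min(d_2,1)-1>0.$$
A pair of words $i=(a,b)$ acts on $\mathbf U=U_1\times U_2$, and we write $z_i=i(0)$.

A function $F$ on $\mathbf U$ is *$B$-regular* if $\|\nabla F\|_{C^1}\le B$ and both partial gradients have length at least $1/B$. A function $G$ is *$B$-transverse* to $F$ if $\|\nabla G\|_{C^1}\le B$ and $|\nabla F\wedge\nabla G|\ge1/B$.

**Proposition 2.2.** *Fix $B,R,\varepsilon>0$. As $\rho\to0$, one can delete $o(\rho^{-d})$ of the pairs with both sizes in $[\rho/R,R\rho]$ so that the remaining set $\mathcal A$ satisfies*
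$$\#\{i\in\mathcal A:|F(z_i)|\le B\rho\}\le\rho^{-\sigma-\varepsilon},\tag{S1}$$
$$\#\{i\in\mathcal A:|F(z_i)|,|G(z_i)|\le B\rho\}\le\rho^{-\sigma+\kappa-\varepsilon}\tag{S2}$$
*for every $B$-regular $F$ and every $G$ that is $B$-transverse to $F$.*

*Proof.* After changing $B$ and $R$, we may use the coordinates of Lemma 2.1 in both factors. The possible differentials $\Pi$ of $F$, or of $(F,G)$, form a compact set. Put $\gamma=1$ in the first case and $\gamma=1+\kappa$ in the second.

In the second case, some $2\times2$ minor of $\Pi$ that uses one coordinate from each factor is $\gtrsim1$. Indeed, if all these minors vanished, the two rows would be proportional.

Fix a small $\varepsilon'$ and then a small $\tau$. Let $\mathcal Q_k$ be the partition of $K_1\times K_2$ into products of maximal cylinders of diameter at most $\tau^k$. With $\mu=\mu_1\times\mu_2$ and $B'$ large in terms of $B$ and $R$, put
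$$\Phi_k(z)=\tau^{-kd}\mu\{z':|z'-z|\le2\tau^k,\ |\Pi(z'-z)|\le B'\tau^{k+1}\}\lesssim1.$$
We claim that, for some $m_0=m_0(\tau)$,
$$\mathbb E_\mu[\Phi_k\mid\mathcal Q_{k-m_0}]\lesssim\tau^\gamma\log^2(1/\tau).\tag{2.1}$$

Divide $[1,2]\cdot SO(n)$ into cells of equal measure and diameter less than $\tau$. Apply Lemma 2.1 to one point $g_i$ from each cell, with $\eta\le\tau$ so small that the $s_i$ are distinct.

In any cylinder $aK_1$, the cylinders $as_iK_1$ have comparable measures and bounded overlap. They fill a proportion of $aK_1$ that is bounded below in terms of $\tau$. Repeating the construction in their complement a bounded number of times, we cover all but a proportion $\tau^2$ of any cylinder by disjoint families of this kind. We do the same in $K_2$. It suffices to bound the mean of $\Phi_k$ over a product of two families.

If $m_0$ is large, the points $z,z'$ in the definition of $\Phi_k$ lie in the same member of this product. Up to fixed orthogonal maps in the two factors,
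$$z'-z=(g_iX,\,g_{i'}Y)+O(\tau^{k+1}).$$
Here $X,Y$ are rescaled differences of points of $K_1$ and of $K_2$, and they do not depend on $i,i'$. For uniformly distributed $g\in[1,2]\cdot SO(n)$, the vector $gX$ has density $O(|X|^{-n})$ on the ball of radius $2|X|$.

Put $\theta=\tau^{k+1}$. The proportion of $(i,i')$ for which $|\Pi(z'-z)|\le B'\theta$ is therefore
$$\lesssim\min\Big(1,\frac\theta{|X|},\frac\theta{|Y|}\Big),\qquad\text{respectively}\qquad\lesssim\min\Big(1,\frac\theta{|X|}\Big)\min\Big(1,\frac\theta{|Y|}\Big).$$
The second bound uses the mixed minor. Integrating over $|X|,|Y|\lesssim\tau^k$ with Ahlfors regularity proves (2.1).

Call a cell of $\mathcal Q_{k+1}$ *bad* for $\Pi$ if $\Phi_k>\tau^{\gamma-\varepsilon'}$ throughout it. By (2.1), this has conditional probability at most $\varepsilon'$ given $\mathcal Q_{k-m_0}$. Let $N=\lfloor\log\rho/\log\tau\rfloor$, and apply Azuma's inequality in each residue class modulo $m_0+1$. Outside a set of measure $o(1)$, every point has at most $2\varepsilon'N$ bad cells up to level $N$, for each $\Pi$ in a fixed finite $\tau$-net. Delete the pairs whose cylinders lie in the exceptional set, and mark a nonexceptional point in each remaining cylinder.

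Let $E$ be the set of marked points of the pairs counted in (S1) or (S2). Work inside one cell of $\mathcal Q_2$, where the differential is within $O(\tau)$ of one $\Pi$ in the net. Suppose that a cell of $\mathcal Q_k$, with $k<N$, has a child that meets $E$ and is not bad. Then all its children meeting $E$ lie in the set measured by $\Phi_k(z)$, for a point $z$ with $\Phi_k(z)\le\tau^{\gamma-\varepsilon'}$. So there are $O(\tau^{\gamma-d-\varepsilon'})$ of them. In any case there are $O(\tau^{-d})$.

The number of leaves of a finite tree is at most the largest product of branching numbers along a branch. Hence our count is
$$O_\tau\big(C^N\tau^{-(d-\gamma+\varepsilon'+2d\varepsilon')N}\big),$$
with $C$ independent of $\tau$. This proves the proposition when $\varepsilon'$ and $\tau$ are small. ∎

## 3. The tree of a level set

### 3.1. Paths and weights

From now on, $c$, $C$ and implied constants depend only on the two systems. So do $B$ and $R$, which are taken sufficiently large. We choose $\varepsilon$ small, then $\rho$ small, and put $\ell=\log(1/\rho)$. Finally we let an integer $k$ tend to infinity, and put
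$$q=C_*k,\qquad J=16q,\qquad M=\lfloor\sqrt J\rfloor.$$
Here $C_*$ is a large integer depending only on the systems. The notation $o(1)$ refers to $k\to\infty$.

Take $\mathcal A$ from Proposition 2.2. After deleting $o(\rho^{-d})$ further pairs, (S1) also holds for the dual pairs $i^*$. Elements of $\mathcal A$ are *letters*. Finite strings of letters are *paths*, and they act on $\mathbf U$ by composition.

Choose long words $a_0,b_0$ whose cylinders contain the point given in Theorem 1.3. Choose their sizes, and a scalar multiple $f_0$ of $f\circ(a_0,b_0)$, so that both partial gradients of $f_0$ have length $\asymp1$. For $\lambda\in\mathbb R$ and a path $w$ with components $(a,b)$, put
$$F_w=\rho^{-|w|}(f_0\circ w-\lambda),\qquad t(w)=F_w(0),\qquad \xi(w)=\nabla F_w(0),$$
$$\beta(w)=(\beta(a_0a),\beta(b_0b)),\qquad G_w=t(w)+\xi(w)\cdot h_{\beta(w)}.$$
Here $h$ acts factor by factor.

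Fix a large constant $R_0$ and a Lipschitz function $\chi:\mathbb R^{2n}\to[0,1]$. We require $\chi=1$ where both $|\log|\xi_l||\le R_0$, and $\chi=0$ where one of them exceeds $R_0+1$. The *weight* $m(w)$ is the product of $\chi(\xi(u))$ over all prefixes $u$ of $w$, including $w$. We call $w$ *admissible* if $m(w)>0$.

Since $\nabla f$ is continuous, we can take $a_0,b_0$ so long, depending on $k$, that
$$\|F_w-G_w\|_{C^1}\le\rho^{J^2}\quad\text{for all admissible }w.$$
We only compare paths whose lengths differ by at most $20J$. The resulting errors are at most $\rho^{J^2-O(J)}$, far below every scale that we use, and we omit them.

For admissible $u$ we have
$$t(uv)=\rho^{-|v|}G_u(z_v),\qquad \xi(uv)=A\,\xi(u),\qquad A=\rho^{-|v|}D(h_{\beta(u)}\circ v)(0)^T.\tag{3.1}$$
Call $v$ *balanced* if both sizes of each prefix $v'$ lie between $\rho^{|v'|}/C_1$ and $C_1\rho^{|v'|}$. For a suitable $C_1$, every subpath of an admissible path is balanced. For balanced $v$, the matrices $A^{\pm1}$ are uniformly bounded and Lipschitz in $\beta(u)$. If two admissible paths share their last $r$ letters, their values of $\beta$ differ by $O(\rho^r)$.

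Let $C_0-1$ bound the oscillation of $F_u$ for admissible $u$. An admissible path is *alive* if $|t|\le C_0$. If $uv$ is admissible and $|t(uv)|\le\rho^{-|v|}$, then $u$ is alive.

**Lemma 3.1.** *Let $u$ be admissible and $1\le j\le20J$.*

(a) *At least $c\rho^{-d}$ letters $i$ satisfy $\chi(\xi(ui))=1$.*

(b) *At most $\rho^{-(\sigma+\varepsilon)j}$ balanced paths $v$ of length $j$ have $t(uv)$ in a given unit interval. Moreover, summing over all balanced $v$ of length $j$,*
$$\sum_v e^{-|t(uv)|/2}\lesssim\rho^{-(\sigma+\varepsilon)j}e^{-|t(u)|}.$$

*Proof.* For (a), take the pairs whose $l$-th size is comparable to $\rho/|\xi_l(u)|$. Only $o(\rho^{-d})$ of these were deleted.

For (b), suppose that a prefix $v'$ is known. Apply (S1) to $\rho^{-|v'|}G_u\circ v'$, minus a constant, to bound the choices of the next letter. For the last assertion, sum over unit intervals and use $|t(uv)|\ge2(|t(u)|-C_0)$. ∎

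### 3.2. Resonances on the circle

When $n=1$, some paths will be called *resonant*, as defined below. When $n\ge2$, none are. Put $m^\circ(w)=0$ if some prefix of $w$ is resonant, and $m^\circ(w)=m(w)$ otherwise. Our basic quantity is
$$N_T=\sum_{|w|=T}m^\circ(w)\,e^{-|t(w)|}.$$

For the rest of this subsection, $n=1$. If $w$ is alive, the curve $G_w=0$ is the graph of a Möbius map $g(w)$, which lies in a fixed compact subset of $PGL_2(\mathbb R)$. If $v=(a,b)$ and $uv$ is alive, then $g(uv)=b^{-1}g(u)a$. Note that $\|\operatorname{Ad}a^{\pm1}\|\asymp1/r(a)$.

Let $\Lambda_l\subset\mathfrak{sl}_2\oplus E_l$ be the lattices of the two systems. Let $\mathcal Y$ be the set of $y\in PGL_2(\mathbb R)$ for which some map $s\operatorname{Ad}(y)\oplus Y'$ sends $\Lambda_1$ into $\Lambda_2$, with
$$0<|s|\le\rho^{-C_2k},\qquad\|Y'\|\le\rho^{-C_2k}.$$
The constant $C_2$ comes from the proof of Lemma 3.4. The set $\mathcal Y$ is invariant under $y\mapsto bya^{-1}$. Counting integer matrices shows that it has at most $\rho^{-Ck}$ elements in a fixed compact set. We take $C_*$ so large that every exponent $Ck$ arising in this section is at most $\sigma q/4$.

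An alive path $w$ is *resonant* if $\operatorname{dist}(g(w),\mathcal Y)\le\rho^{4q}$. Distances on the projective line are chordal.

**Lemma 3.2.** *Let $u$ be alive, and let $y$ lie in a fixed compact set, with $\operatorname{dist}(y,g(u))\ge\rho^s$. Consider the balanced paths $v$ of length at least $r$ for which $z_v=(x,x')$ satisfies*
$$\operatorname{dist}(g(u)x,x')\lesssim\rho^r,\qquad \operatorname{dist}(g(u)x,yx)\lesssim\rho^{s+2r}.$$
*There are at most $C^r$ possibilities for their first $r$ letters.*

*Proof.* The fixed point equation of $g(u)^{-1}y$ is given by a polynomial of degree at most two and of norm $\gtrsim\rho^s$. Its value at $x$ is $O(\rho^{s+2r})$. So $x$ lies in one of two intervals of length $O(\rho^r)$, and $z_v$ lies in one of two balls of radius $O(\rho^r)$. Each of the first $r$ letters then has $O(1)$ choices. ∎

**Lemma 3.3.** *For $T\ge2q$, the resonant paths of length $T$ with no resonant proper prefix have total weight at most $\rho^{-3\sigma q/2}N_{T-2q}$.*

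*Proof.* Write such a path as $uv$, where $v=(a,b)$ has length $2q$. Choose $y\in\mathcal Y$ within $\rho^{4q}$ of $g(uv)$, and put $y_u=bya^{-1}\in\mathcal Y$. Then
$$g(u)^{-1}y_u=a\,\big(g(uv)^{-1}y\big)\,a^{-1}.$$
This element is within $O(\rho^{2q})$ of the identity, and it moves $a(0)$ by $O(\rho^{6q})$.

For a given $u$ there are at most $\rho^{-Ck}$ choices of $y_u$. Each is farther than $\rho^{4q}$ from $g(u)$, since $u$ is alive and not resonant. Lemma 3.2 leaves $C^q$ choices for the first $q$ letters of $v$. Lemma 3.1 leaves $O(\rho^{-(\sigma+\varepsilon)q})$ choices for the rest. Now sum over $u$. ∎

**Lemma 3.4.** *Let $u$ be alive and not resonant. At most $C^k$ alive paths $uv$ with $|v|=k$ have $g(uv)$ within $\rho^{8q}$ of a given element.*

*Proof.* We first show that, for $\zeta,\zeta'\in\mathbb P^1(\mathbb C)$, only $O(N^2)$ words $a$ of length at most $N$ satisfy $a\zeta=\zeta'$. Replace $U$ and $U^-$ by the discs with these diameters. Let $a''$ be the longest suffix with $a''\zeta\in U^-$, or the empty word if there is none. It is determined by $\zeta$ and its length. The next two generators bring the point into $U$, so the remaining prefix is determined by $\zeta'$ and its length.

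Let $(a_i,b_i)$ be the components of the paths $v$ in question. Each pair comes from at most $C^k$ balanced paths. A subgroup of $PGL_2(\mathbb R)$ that is not absolutely irreducible on $\mathfrak{sl}_2$ preserves a set of one or two points of $\mathbb P^1(\mathbb C)$. If this holds for both groups $\langle a_ia_1^{-1}\rangle$ and $\langle b_ib_1^{-1}\rangle$, there are only $O((k\ell)^4)$ pairs, and we are done. So assume that one of the groups is absolutely irreducible.

Consider the linear equations
$$Y\,\tilde a_i\tilde a_1^{-1}=\tilde b_i\tilde b_1^{-1}\,Y.$$
In lattice bases they have boundedly many unknowns and integer coefficients of size $O(\rho^{-2k})$. The map $Y_0=\operatorname{Ad}g(u)\oplus0$ satisfies them up to $\rho^{8q-Ck}$. By Cramer's rule, an exact solution lies within $\rho^{8q-Ck}$ of $Y_0$, and the solution space has an integer basis with norms at most $\rho^{-C_2k/2}$. Some basis element $Y$ therefore has a nonzero $\mathfrak{sl}_2$ block.

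By Schur's lemma, this block is invertible, is unique up to a scalar, and preserves the Killing form up to a scalar. So it equals $s\operatorname{Ad}(y)$ for some $y$. The off-diagonal blocks of $Y$ vanish, because they intertwine an unbounded irreducible representation with an orthogonal one. Thus $y\in\mathcal Y$ and $\operatorname{dist}(g(u),y)\le\rho^{8q-Ck}\le\rho^{4q}$, a contradiction. ∎

### 3.3. Record times

We return to general $n$. Call $T$ a *record time* if $N_T>0$ and
$$N_T\ge\rho^{-(\sigma-\varepsilon)j}N_{T-j}\qquad(0\le j\le T).$$

**Lemma 3.5.** *For large $k$, there is a nonempty open set of $\lambda$ having a record time $T\ge3J$.*

*Proof.* Let $T_1=20J$. The paths of length $T_1$ have total weight at least $(c\rho^{-d})^{T_1}$, and $m(w)$ does not depend on $\lambda$. Hence the mean of $\sum_{|w|=T_1} m(w)e^{-|t(w)|}$, over the $\lambda$ for which the empty path is alive, is $\gtrsim(c\rho^{-\sigma})^{T_1}$. By Lemma 3.1, the sum is always $O(\rho^{-(\sigma+\varepsilon)T_1})$.

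If $n=1$, discard the $\lambda$ for which $g(\emptyset)$ is within $\rho^q$ of $\mathcal Y$. They have measure $O(\rho^{q-Ck})$, so their contribution is negligible. For the other $\lambda$, no path of length less than $2q$ is resonant, by the conjugation used in Lemma 3.3. By that lemma, the paths with a resonant prefix contribute
$$O\big(T_1\,\rho^{\sigma q/2}\rho^{-(\sigma+\varepsilon)T_1}\big),$$
which is also negligible when $\varepsilon$ is small.

So $N_{T_1}>\rho^{-(\sigma-\varepsilon/2)T_1}$ for some $\lambda$. This persists on an open set, because $N_{T_1}$ is lower semicontinuous in $\lambda$. The quantity $\rho^{(\sigma-\varepsilon)T}N_T$ exceeds $\rho^{-10\varepsilon J}$ at $T_1$, and it is $O(\rho^{-6\varepsilon J})$ for $T<3J$. Its maximum over $T\le T_1$ is attained at the required record time. ∎

## 4. Entropy at a record time

Throughout §§4 and 5, $T\ge3J$ is a record time. All estimates are uniform in $\lambda$ and $T$. We give the paths of length $T$ the probability
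$$\mathbb P(w)=m^\circ(w)e^{-|t(w)|}/N_T,$$
and write $H$ for Shannon entropy. Lemma 3.1 with $j=1$ gives
$$\mathbb E\,e^{|t|/2}\lesssim\rho^{-2\varepsilon}.\tag{4.1}$$
In particular, $|t|\le J$ with probability $1-o(1)$.

### 4.1. Lower bounds

**Lemma 4.1.** *If $w=uv$ with $|v|=j\le 3J$, then $H(v\mid u)\ge(\sigma-\varepsilon)j\ell-O(1)$.*

*Proof.* Let $Q(u)=m^\circ(u)e^{-|t(u)|}/N_{T-j}$, which is a probability. Since $|t(u)|\le|t(uv)|+C_0$, we have $\mathbb P(uv)\lesssim\rho^{(\sigma-\varepsilon)j}Q(u)$. Now use $\mathbb E\log(\mathbb P(u)/Q(u))\ge0$. ∎

Put $\sigma_0=0$ if $n\ge2$, and $\sigma_0=\sigma$ if $n=1$.

**Lemma 4.2.** *The last $2J$ letters of $w$ have entropy at least $(2\sigma_0+c_1)J\ell$, where $c_1>0$ depends only on the systems.*

*Proof.* For $n\ge2$ this follows from Lemma 4.1. Let $n=1$, and write $w=uvv'$ with $|v|=k$ and $|v'|=2J$.

Call $w$ *ambiguous* if $|t(w)|\le J$ and some path $u\tilde vv'$ of positive probability has $|t|\le J$ and $\operatorname{dist}(g(uv),g(u\tilde v))>\rho^{8q}$. In that case $z_{v'}$ is within $O(J\rho^{2J})$ of both graphs. Given $u,v,\tilde v$, Lemma 3.2 with $s=r=J/2$ leaves $C^J$ choices for the first $J/2$ letters of $v'$. So the ambiguous paths have total weight
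$$\lesssim JC^J\rho^{-(\sigma+\varepsilon)(2k+3J/2)}N_{T-2J-k}=o(N_T).$$

By Lemma 3.4, outside an event of probability $o(1)$, the pair $(u,v')$ determines $v$ up to $C^k$ choices. Thus $H(v\mid u,v')=O(k)$, and Lemma 4.1 gives
$$H(v')\ge(\sigma-\varepsilon)(2J+k)\ell-O(k).$$
We may take $c_1=\sigma/(32C_*)$. ∎

### 4.2. Rectangles

Write $\hat\xi=\xi/|\xi|$. The *$r$-type* of an admissible path $u$ consists of:

- its last $r$ letters;
- the dyadic cube of side $\asymp\rho^r$ containing $\hat\xi(u)$;
- the dyadic interval of length $\asymp\rho^{5\varepsilon r}$ containing $|\xi(u)|$.

The dyadic grids are translated by a vector that will be chosen in Lemma 5.1. For $w=uv$ with $|v|=j$, let $\mathcal P_{j,r}$ be the partition according to $v$ and the $r$-type of $u$. Put $\mathcal P_j=\mathcal P_{j,j+2}$. Averages over $j$ are taken over $M\le j<J$.

A *random rectangle of depth $j$* is obtained as follows. Choose $uv$ according to $\mathbb P$. Then, independently, resample $u'$ given the $\mathcal P_j$-atom of $uv$, and resample $v'$ given $u$. Put $\hat\xi=\hat\xi(u)$, $h=h_{\beta(u)}$, and
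$$\dot\xi=\rho^{-j}(\hat\xi(u')-\hat\xi(u)),\qquad\dot\beta=\rho^{-j}(\beta(u')-\beta(u)).$$
Both vectors are $O(\rho^2)$, and $\dot\xi\cdot\hat\xi=o(1)$. Since $h_{\beta(u')}=h_{\rho^j\dot\beta}\circ h$, we have
$$\rho^{-j}\big(\hat\xi(u')\cdot h_{\beta(u')}-\hat\xi\cdot h\big)=p\circ h+o(1),\tag{4.2}$$
where
$$p(Z)=\dot\xi\cdot Z+\sum_{l=1,2}\Big(2(\dot\beta_l\cdot Z_l)(\hat\xi_l\cdot Z_l)-|Z_l|^2\,\hat\xi_l\cdot\dot\beta_l\Big).$$
The *displacement* of the rectangle is $\Delta=p(hz_{v'})-p(hz_v)=O(\rho^2)$.

**Proposition 4.3.** *The average over $j$ of $\operatorname{Prob}(|\Delta|>\rho^{20})$ is at least a constant $c_2>0$ depending only on the systems.*

*Proof.* With probability $1-o(1)$, $u$ is alive. The hyperplane $W=\{Z:t(u)+\xi(u)\cdot Z=0\}$ then lies at bounded distance from $0$. Let $\|p\|$ be the norm of the nonconstant coefficients of $p|_W$, in orthonormal coordinates centred at the point of $W$ nearest to $0$. Call $(u,u')$ *spread* if $u$ is alive and $\|p\|>\rho^4$.

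*Step 1: many pairs are spread.* Fix $uv$ with $u$ alive. We count the atoms of $\mathcal P_{j+1}$ that can contain $u'v$ when $\|p\|\le\rho^4$. Write $u'=\cdots i_2i_1y$, where $y$ is the known suffix of length $j+2$. Then $\beta(u')\in y^*i_1^*i_2^*(\mathbf U)$.

Suppose that $n\ge2$. We claim that the quadratic part of $p$ vanishes on $\hat\xi^\perp$ only if $\dot\beta=0$. Testing it on $(X,0)$ with $X\perp\hat\xi_1$ gives $\hat\xi_1\cdot\dot\beta_1=0$, and similarly $\hat\xi_2\cdot\dot\beta_2=0$. Testing it on
$$\big(X+\hat\xi_1/|\hat\xi_1|^2,\ -\hat\xi_2/|\hat\xi_2|^2\big)$$
then gives $\dot\beta_1\cdot X=0$. So $\dot\beta_1=0$, and likewise $\dot\beta_2=0$. By compactness, $|\dot\beta|\lesssim\|p\|\le\rho^4$. This leaves $O(1)$ choices for $i_1$ and $i_2$.

Suppose that $n=1$, and put $\phi(\beta)=\beta_1/\hat\xi_1+\beta_2/\hat\xi_2$. The quadratic coefficient of $p|_W$ is comparable to $\phi(\dot\beta)$. So $\phi(\beta(u'))$ is known up to $O(\rho^{j+4})$. Apply the dual form of (S1) to $\rho^{-j-2}\phi\circ y^*$, and then to $\rho^{-j-3}\phi\circ y^*i_1^*$. This leaves $\rho^{-2\sigma-2\varepsilon}$ choices for $i_1$ and $i_2$.

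In both cases the two letters determine $\dot\beta$ up to $O(\rho^4)$. The linear part of $p|_W$ then determines $\dot\xi$ up to $O(\rho^4)$. By (3.1), the $(j+3)$-type of the parent of $u'$ has $O(\rho^{-5\varepsilon})$ possibilities. In total there are $O(\rho^{-2\sigma_0-7\varepsilon})$ atoms. Without any assumption on $u$ or $p$, there are at most $\rho^{-C}$.

Given $uv$, the path $u'v$ has the conditional law on the $\mathcal P_j$-atom. Therefore
$$H(\mathcal P_{j+1}\mid\mathcal P_j)\le(2\sigma_0+7\varepsilon)\ell+O(1)+C\ell\operatorname{Prob}(\text{spread}).$$
Also $H(\mathcal P_M)=o(J)$, and $\mathcal P_J$ determines the last $2J$ letters. Summing over $j$ and using Lemma 4.2, we find that the average of $\operatorname{Prob}(\text{spread})$ is at least a positive constant, which we call $2c_2$.

*Step 2: spread pairs rarely have small displacement.* Fix $u,u',v$ with $(u,u')$ spread. We claim that the conditions $|t(uv')|\le J$ and $|\Delta|\le\rho^{20}$ confine the first four letters of $v'$ to a set of size
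$$O(\rho^{-4\sigma+\kappa-4\varepsilon}).\tag{4.3}$$
Each of these letters is subject to (S1), so it suffices to apply (S2) to one of them.

Let $\pi$ be orthogonal projection onto $W$, and put $\tilde p=(p\circ\pi-p(hz_v))/\|p\|$. The gradient of $\tilde p$ is orthogonal to $\xi(u)$. The point $Z'=hz_{v'}$ is within $o(1)$ of $W$, so $|\tilde p(Z')|\le2\rho^{16}$.

If $|\nabla\tilde p(Z')|\le\rho^2$, then the Hessian of $\tilde p$ has norm $\asymp1$. Let $e$ be a unit eigenvector for its eigenvalue of largest modulus. Then (S2) applies to the first letter, with $F=G_u$ and $G=(\partial_e\tilde p)\circ h$.

Otherwise, let $y$ consist of the first three letters. The set $hy(\mathbf U)$ has diameter $O(\rho^3)$, so $|\nabla\tilde p|$ is comparable on it to $\gamma=|\nabla\tilde p(hz_y)|\gtrsim\rho^2$. Then (S2) applies to the fourth letter, with
$$F=\rho^{-3}G_u\circ y,\qquad G=\gamma^{-1}\rho^{-3}\,\tilde p\circ h\circ y.$$
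This proves the claim.

Let $\pi_j(u)$ be the largest conditional probability, given $u$, that the next four letters lie in a set of size (4.3). Apart from an event of probability $o(1)$, they lie in a set of size $\rho^{-4\sigma-4\varepsilon}$ determined by $u$. Hence their conditional entropy is at most
$$(4\sigma+4\varepsilon-\kappa\,\mathbb E\pi_j)\ell+O(1).$$
By the chain rule and Lemma 4.1, its average over $j$ is at least $4(\sigma-\varepsilon)\ell-o(1)$. So the average of $\mathbb E\pi_j$ is $O(\varepsilon)$. Finally,
$$\operatorname{Prob}(|\Delta|>\rho^{20})\ge\operatorname{Prob}(\text{spread})-\mathbb E\pi_j-o(1),$$
and the proposition follows. ∎

## 5. Drift and persistence of growth

### 5.1. Choosing a depth

Fix Lipschitz functions $\varphi_s:\mathbb R\to[0,1]$, $s\ge1$, that determine weak convergence of probability measures. Put
$$\operatorname{dist}(\nu,\nu')^2=\sum_s2^{-s}\big(\nu(\varphi_s)-\nu'(\varphi_s)\big)^2,\qquad V(\mathcal P)=\sum_s2^{-s}\,\mathbb E\operatorname{Var}(\varphi_s(t)\mid\mathcal P).$$
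If $\mathcal P'$ refines $\mathcal P$, then $V(\mathcal P)-V(\mathcal P')$ is the mean square distance between the two conditional laws of $t$.

**Lemma 5.1.** *The grids and the depth $j\in[M,J)$ can be chosen so that*
$$V(\mathcal P_j)-V(\mathcal P_{j,j+M})=o(1),\qquad\operatorname{Prob}(|\Delta|>\rho^{20})\ge c_2/2.$$

*Proof.* Write $w=uv$ with $|v|=j$. The atom of $\mathcal P_{j+2M}$ determines $v$ and the last $j+M$ letters of $u$. By (3.1), it determines $\hat\xi(u)$ up to $O(\rho^{j+2M})$ and $|\xi(u)|$ up to $O(\rho^{5\varepsilon(j+2M)})$. It therefore determines the atom of $\mathcal P_{j,j+M}$, unless one of these two quantities is that close to the boundary of its cell.

For a random translation of the grids, the exception has probability $O(\rho^{5\varepsilon M})$. Fix a translation for which its average probability over $j$ is $o(1)$. Conditional expectation is the best mean square predictor, so on average over $j$,
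$$V(\mathcal P_j)-V(\mathcal P_{j,j+M})\le V(\mathcal P_j)-V(\mathcal P_{j+2M})+o(1).$$
The right side telescopes, and its average is $O(M/J)+o(1)$. The left side is nonnegative. By Proposition 4.3, the second requirement holds for a proportion at least $c_2/2$ of the depths, so some depth satisfies both. ∎

### 5.2. A product model

Fix this $j$. We first show that recent resonances can be ignored. Consider the paths of length $T$ or $T+1$ whose first resonant prefix has length greater than $T-J$. By Lemmas 3.1 and 3.3 and the record property,
$$\sum m(w)e^{-|t(w)|}\le\rho^{\sigma q/2-O(\varepsilon J)}N_T=o(N_T),\tag{5.1}$$
where the sum is over these paths.

Choose an admissible representative $\bar u$ of each $(j+2)$-type. For admissible $u$ of length $T-j$, and $v$ of length $j$, put
$$\Psi(u,v)=\frac{m(uv)}{m(u)},\qquad\bar t(u,v)=\frac{|\xi(\bar u)|}{|\xi(u)|}\,t(uv).$$
Let $\bar{\mathbb P}$ be the probability proportional to $m^\circ(u)\Psi(\bar u,v)e^{-|\bar t(u,v)|}$.

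**Lemma 5.2.** *The total variation distance between $\mathbb P$ and $\bar{\mathbb P}$ is $o(1)$.*

*Proof.* Both $\Psi(u,v)$ and $\Psi(\bar u,v)$ vanish unless $v$ is balanced. By (3.1) they differ by $O(j\rho^{5\varepsilon j})$. Also $|e^{-|t|}-e^{-|\bar t|}|\lesssim\rho^{5\varepsilon j}e^{-|t|/2}$. By Lemma 3.1, these changes have total mass
$$\lesssim j\rho^{5\varepsilon j}\rho^{-(\sigma+\varepsilon)j}N_{T-j}\le j\rho^{3\varepsilon j}N_T.$$
Now use (5.1). ∎

Conditional laws under the two measures are consequently close in mean, and $\bar t-t\to0$ in probability. So Lemma 5.1 holds for $\bar{\mathbb P}$ and $\bar t$, up to $o(1)$.

### 5.3. The next record

**Proposition 5.3.** *For all large $k$, if $T\ge3J$ is a record time, then so is $T+1$.*

*Proof.* Suppose that this fails along a sequence $k\to\infty$. Sample a rectangle using $\bar{\mathbb P}$, and put
$$e=\bar t(u,v')-\bar t(u,v),\qquad e'=\bar t(u',v')-\bar t(u',v).$$
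By (3.1) and (4.2),
$$e'-e=|\xi(\bar u)|\,\Delta+o(1).\tag{5.2}$$
This identity holds for all $v,v'$ whenever $u$ and $u'$ have the same $(j+2)$-type. Its right side is $O(\rho^2)$, and it is $o(1)$ if $u$ and $u'$ have the same $(j+M)$-type.

*All four corners are typical.* Each of $(u,v)$, $(u',v)$ and $(u,v')$ has law $\bar{\mathbb P}$. Consider the event $|\bar t(u,v)-\bar t(u',v)|\le A$. By (4.1), its probability is close to $1$ when $A$ is large. On this event, (5.2) gives $|\bar t(u,\cdot)-\bar t(u',\cdot)|\le A+1$, and hence
$$\bar{\mathbb P}(v'\mid u)\le \exp(2A+2)\,\bar{\mathbb P}(v'\mid u').$$
So the law of $(u',v')$, restricted to this event, is at most $\exp(2A+2)\,\bar{\mathbb P}$.

Let $\nu(u,v)$ be the conditional law of $\bar t$ on the $\mathcal P_{j,j+M}$-atom of $(u,v)$. By Lemma 5.1, at all four corners it is close to the conditional law on the $\mathcal P_j$-atom. Therefore, in probability,
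$$\operatorname{dist}\big(\nu(u,v),\nu(u',v)\big)\to0,\qquad\operatorname{dist}\big(\nu(u,v'),\nu(u',v')\big)\to0.\tag{5.3}$$

*Changing the future translates the law.* For $x\in\mathbb R$ and a probability $\nu$ on $\mathbb R$, define the probability $S_x\nu$ by
$$\int\varphi\,dS_x\nu\ \propto\ \int\varphi(t+x)\exp(|t|-|t+x|)\,d\nu(t).$$
This is a continuous action of $\mathbb R$. By (5.2), replacing $v$ by $v'$ adds $e+o(1)$ to $\bar t$ throughout the $(j+M)$-type of $u$. The product form of $\bar{\mathbb P}$ now gives
$$\operatorname{dist}\big(\nu(u,v'),S_e\nu(u,v)\big)\to0,\qquad\operatorname{dist}\big(\nu(u',v'),S_{e'}\nu(u',v)\big)\to0.\tag{5.4}$$

By (4.1), we may pass to a subsequence along which $(\nu(u,v),e,e')$ converges in law, say to $(\nu,e,e+D)$. By (5.3) and (5.4), almost surely $S_D\nu=\nu$. We also have $|D|\lesssim\rho^2$ and $\int\exp(|t|/2)\,d\nu<\infty$ almost surely. By Lemma 5.1, $D\ne0$ with probability at least $c_2/2$.

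*The limit is evenly spread.* Suppose that $D\ne0$. Translation by $D$ multiplies the measure $\eta=\exp(|t|)\,\nu$ by a constant. The finite exponential moment forces this constant to lie between $\exp(-|D|/2)$ and $\exp(|D|/2)$. Since $\nu$ has mass one, summing a geometric series gives $\eta([0,|D|))\gtrsim|D|$. Hence $\nu$ gives mass $\gtrsim\rho$ to every open interval of length $\rho/3$ in $[-C_0,C_0]$.

The conditional law of $t$ under $\mathbb P$, given $\mathcal P_{j,j+M}$, also converges in law to $\nu$. So for large $k$ there are atoms, of total probability at least $c_2/4$, on which $t$ falls in each interval of length $\rho$ in $[-C_0,C_0]$ with conditional probability $\gtrsim\rho$.

*The tree grows.* Fix such an atom and a path $w_1$ in it. Take the $c\rho^{-d}$ letters $i$ that Lemma 3.1(a) provides for $w_1$. On the atom, $\xi(w)$ and $\beta(w)$ vary by $o(1)$. Hence every $w$ in it satisfies
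$$\chi(\xi(wi))\ge\tfrac12,\qquad t(wi)=\rho^{-1}(t(w)-x_i)+o(1),$$
where $x_i=t(w_1)-F_{w_1}(z_i)$ and $|x_i|\le C_0-1$. Using (5.1), we obtain
$$\frac{N_{T+1}}{N_T}\ge\mathbb E\sum_i\chi(\xi(wi))\exp(-|t(wi)|)-o(1)\gtrsim\rho^{1-d}=\rho^{-\sigma}.$$
The implied constant does not depend on $\rho$, so the ratio exceeds $\rho^{-(\sigma-\varepsilon)}$. Thus $T+1$ is a record time, a contradiction. ∎

*Proof of Theorem 1.3.* Fix a large $k$, and let $\lambda$ lie in the open set of Lemma 3.5. By Proposition 5.3, $N_T\to\infty$. So for every large $T$, some path $w$ of length $T$ has $|t(w)|\le T\log\#\mathcal A$. Then $f_0(z_w)\to\lambda$, and the distance from $z_w$ to $K_1\times K_2$ tends to zero. Hence $\lambda\in f_0(K_1\times K_2)$. ∎

## 6. Proof of Main Theorem

### 6.1. Heights along geodesics

Let $\Gamma$ be a torsion-free subgroup of finite index in the group of automorphisms of $\Lambda$ that preserve $\mathbb H$. The function $\log\operatorname{Ht}$ is $1$-Lipschitz. By reduction theory, it is proper and bounded below on $\Gamma\backslash\mathbb H$. On a bounded subset of $\mathbb H$, only finitely many $z\in\mathcal Z$ realize the maximum defining $\operatorname{Ht}$.

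Represent boundary points by null vectors. The maximum of $|\langle x,z\rangle|^{-1}$ along the geodesic from $p_-$ to $p_+$ is
$$\operatorname{Ht}_z(p_-,p_+)=\left(\frac{-\langle p_-,p_+\rangle}{2\langle p_-,z\rangle\langle p_+,z\rangle}\right)^{1/2}.\tag{6.1}$$

For the standard lattice, take $p_\pm=(\pm P,1)$ and $z=(\mathbf p,q)$. Let $\theta$ be the angle between $P$ and $\mathbf p$. Then (6.1) equals $1/(q\sin\theta)$, and it is attained at time $\log\cot(\theta/2)$. The vectors that realize $\operatorname{Ht}$ at large times have $\theta\to0$, and $|P-\mathbf p/q|=2\sin(\theta/2)$. So the definitions of $L(P)$ in §§1.1 and 1.2 agree.

### 6.2. Semigroups of returns

Let $v_0$ be a unit tangent vector at a point $o$ with $t_0=\operatorname{Ht}(o)\in I$, and let $\eta$ be small. A *chain* is a sequence of geodesic segments of length at least $10$, on which $\operatorname{Ht}\le e^\eta t_0$, such that the final vector of each is within $2\eta$ of the initial vector of the next.

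By the shadowing lemma, a geodesic follows any chain within $O(\eta)$. The error is $O(e^{-s})$ at points lying at distance at least $s$ from both ends of their segment.

Let $\mathcal W$ be the semigroup of those $\gamma\in\Gamma$ for which some chain starts within $\eta$ of $v_0$ and ends within $\eta$ of $\gamma v_0$. Use upper half-space coordinates in which $o=(0,1)$ and $v_0$ points to $0$. Put $U=\{|x|\le1/2\}$ and $U^-=\{|x|\ge2\}$. Every $\gamma\in\mathcal W$ maps the complement of $U^-$ into $U$, and $r(\gamma)\asymp e^{-\operatorname{dist}(o,\gamma o)}$.

Consider elements of $\mathcal W$ with $\operatorname{dist}(o,\gamma o)\in[T,T+1]$. If $\gamma U$ meets $\gamma'U$, then $\operatorname{dist}(\gamma o,\gamma'o)=O(1)$, and similarly for the inverses. By discreteness, any large set of such elements contains a Schottky system comprising a fixed proportion of them. Let $\delta$ be the supremum of the dimensions of Schottky systems in $\mathcal W$, or $0$ if there are none. It follows that
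$$\#\{\gamma\in\mathcal W:T\le\operatorname{dist}(o,\gamma o)\le T+1\}\lesssim e^{\delta T}.\tag{6.2}$$

Let $E$ be the set of $P$ with $L(P)<e^\eta t_0$ for which a ray to $P$ comes within $\eta$ of $\Gamma v_0$ at arbitrarily large times. Some $\Gamma$-translate of each $P\in E$ lies in $\gamma U$ for infinitely many $\gamma\in\mathcal W$. So (6.2) gives $\dim E\le\delta$.

Conversely, every point in the limit set of a system in $\mathcal W$ has $L(P)=e^{O(\eta)}t_0$. We choose $\eta$ so small that these values lie in $I$.

If $L(P)\in I$, the ray to $P$ has, modulo $\Gamma$, a limit vector of height $L(P)$. By the Lindelöf property, countably many sets $E$ therefore cover $\{P:L(P)\in I\}$. We conclude that
$$\dim\{P:L(P)\in I\}=\sup\delta,\tag{6.3}$$
where the supremum is over the corresponding pairs $(v_0,\eta)$.

### 6.3. Dimension at most one half

**Proposition 6.1.** *If $\delta\le1/2$, then $L(E)$ has measure zero.*

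*Proof.* Fix $P_2\in E$ and $t_1<t_2<L(P_2)$. It suffices to show that $L(E)\cap(0,t_1]$ has measure zero.

Let $X$ be the $\Gamma$-invariant set of limit vectors of rays to points $P\in E$ with $L(P)\le t_1$. It is invariant under the geodesic flow, and $\operatorname{Ht}\le t_1$ on it. So its base points lie within some distance $D$ of $\Gamma o$. Let $R_T$ be the set of $\gamma\in\Gamma$ for which an orbit segment in $X$ of length $T$ runs from $B(o,D)$ to $B(\gamma o,D)$.

Each value in question equals $\operatorname{Ht}_z(p_-,p_+)$, where $z$ lies in a finite set and $p_\pm$ are the endpoints of a vector of $X$ based in $B(o,D)$. These endpoints are covered by $O(\#R_T)$ balls of radius $e^{-T}$. By (6.1), the values have measure $O(e^{-T}(\#R_T)^2)$. If this measure is positive, then $\#R_T\gtrsim e^{T/2}$ for all large $T$. Assume this.

Every vector of $X$ is approached by a ray that passes within $\eta$ of $\Gamma v_0$ both earlier and later. Since $\Gamma\backslash X$ is totally bounded, finitely many connecting segments, up to $\Gamma$, suffice to extend every long segment in $X$ at both ends to a chain defining an element of $\mathcal W$. The segments of length $T$ thus give a set $\mathcal W_T\subset\mathcal W$ with $\#\mathcal W_T\gtrsim e^{T/2}$.

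A long segment of the ray to $P_2$ gives a fixed $\gamma_*\in\mathcal W$. We choose it so that every geodesic shadowing it rises above height $t_2$. Consider the products
$$\gamma\gamma_*\gamma',\qquad\gamma\in\mathcal W_i,\quad\gamma'\in\mathcal W_{T-i},\quad T/3\le i\le2T/3.$$
The segment from $o$ to $\gamma\gamma_*\gamma'o$ has length $T+O(1)$. It exceeds height $t_2$ at a time $i+O(1)$. Away from bounded neighbourhoods of this time and of its two ends, it does not.

So the product determines $i$, then $\gamma$, and then $\gamma'$, up to $O(1)$ choices. There are therefore $\gtrsim Te^{T/2}$ distinct products, contradicting (6.2). ∎

### 6.4. Dimension greater than one half

**Proposition 6.2.** *If $\delta>1/2$, then $\mathscr L\cap I$ contains an interval.*

*Proof.* Among the systems in $\mathcal W$ of dimension greater than $1/2$, choose one, $\mathcal S$, whose limit set spans a sphere $\Sigma$ of least dimension. Let $V$ be the linear span of the null vectors over $\Sigma$. Every system of dimension greater than $1/2$ made of words of $\mathcal S$ also spans $\Sigma$. Extracting a system from words of comparable small size, we may assume that
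$$\#\mathcal S\cdot\min_{a\in\mathcal S,\ x\in U}|Da(x)|^{1/2}>1.\tag{6.4}$$

A doubly infinite sequence over $\mathcal S$ codes a geodesic with endpoints $(p_-,p_+)\in K^-\times K$. Shifting the sequence translates the geodesic by an element of $\Gamma$, and a suitable shift brings any given point of it within bounded distance of $o$. So $\operatorname{Ht}$ attains a maximum $t_2$ on these geodesics. If a sequence attains it, then some shift satisfies $\operatorname{Ht}_z(p_-,p_+)=t_2$ with $z$ in a fixed finite set.

*Step 1: removing the maximum.* For fixed $p_-$ and $z$, this equation reads $\phi(p_+)=0$, where
$$\phi(p)=\big\langle p,\ p_-+2t_2^2\langle p_-,z\rangle z\big\rangle.$$
Normalize null vectors by $\langle p,o\rangle=-1$. Since $\phi(p_-)=2t_2^2\langle p_-,z\rangle^2$ and $K^-$ contains no cusp, the norm of $\phi|_V$ is bounded below.

Since $K$ spans $V$, compactness gives $N_0$ and $c$ such that every linear functional $\psi$ on $V$ satisfies $|\psi|\ge c\|\psi\|$ on some cylinder of length $N_0$. Apply this to $\phi\circ a$ for successive prefixes $a$. We find that $|\phi|\ge C^{-N}$ on all but an exponentially small proportion of the cylinders of length $N$. Moreover, the first $O(N)$ symbols of the past determine $\phi$ up to $C^{-2N}$.

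Thus, for large $N$, there is an exponentially small proportion of *forbidden* words of length $N$ such that every sequence attaining $t_2$ contains one of them.

Choose words $b$ and $w$ at random, of lengths $N$ and $N^2$. With probability tending to $1$, the word $bwb$ contains no forbidden word. Fix $b$ for which this holds for at least half of the $w$, and let $\mathcal S_1$ consist of the corresponding words $bw$. By (6.4), its dimension exceeds $1/2$ for large $N$, so it spans $\Sigma$. The geodesics that it codes have maximal height $t_1<t_2$.

*Step 2: inserting one excursion.* Take a long block $\omega$ of a maximizing sequence, so that every sequence containing $\omega$ rises above $(t_1+t_2)/2$. Consider the sequences
$$\cdots a_{-1}a_0\,\omega\,a_1a_2\cdots,\qquad a_i\in\mathcal S_1.$$
They code the geodesics from $p_-$ to $\omega p_+$, where $p_-$ and $p_+$ range over the limit sets of $\mathcal S_1^{-1}$ and $\mathcal S_1$.

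Far from $\omega$, their heights are uniformly less than $(t_1+t_2)/2$. So the maximal height is the largest of finitely many functions $\operatorname{Ht}_z(p_-,\omega p_+)$. On some product of cylinders it agrees with a single one of them, which we call $f$.

Regard $f$ as a function on $\Sigma\times\Sigma$. By (6.1), a partial gradient of $f$ vanishes only if the orthogonal projection $z'$ of $z$ to $V$ lies in the span of $p_-$ and $\omega p_+$. Since $\langle p_-,z'\rangle\neq0$, the vectors $p_-$ and $z'$ span a plane, and this plane contains only two null lines. So for a given $p_-$, at most one $p_+$ is excluded.

The restrictions of $\mathcal S_1^{\pm1}$ to $\Sigma$ are full Schottky systems. If $\Sigma$ is a circle, they are arithmetic. Indeed, identify $V$ with $\mathfrak{sl}_2(\mathbb R)$, use the lattice $\Lambda\subset V\oplus V^\perp$, and lift $\gamma$ to $\det(\gamma|_V)\,\gamma$. By Theorem 1.3, the values of $f$ on our product of cylinders contain an interval.

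*Step 3: passing to Lagrange numbers.* Let $s$ be one of these values, and take a sequence as in Step 2 with maximal height $s$. Concatenate its blocks $a_{-N}\cdots a_0\,\omega\,a_1\cdots a_N$ for $N=1,2,\dots$, and let $P$ be the point so coded.

Near the successive copies of $\omega$, the maximal heights tend to $s$. Far from them, the heights have upper limit at most $t_1<s$. Hence $L(P)=s$. Since $P$ lies in the limit set of $\mathcal S$, we also have $s\in I$. ∎

*Proof of Theorem 1.2.* Clearly (1) implies (2). If (3) fails, every $\delta$ in (6.3) is at most $1/2$, so Proposition 6.1 shows that (2) fails. If (3) holds, some $\delta$ exceeds $1/2$, and Proposition 6.2 gives (1). ∎
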